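\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{out*}{Outline}
\newtheorem*{notation*}{Notation}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\qm}{\operatorname{Q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CC}{\operatorname{C}}
\newcommand{\BB}{\operatorname{B}}
\newcommand{\HHH}{\operatorname{H}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}

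\begin{document}

\title{Stable commutator length without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that positive stable commutator length does not force a non-abelian free subgroup. This solves the von Neumann--Day problem for quasimorphisms, and for bounded cohomology with trivial coefficients. Specifically, we construct a simple torsion-free Tarski monster in which every non-identity element has positive stable commutator length, and whose space of homogeneous quasimorphisms is infinite-dimensional. We also construct a finitely generated $\Q$-group with these two properties, and a finitely generated periodic group with non-zero second bounded cohomology.
\end{abstract}

\section{Introduction}

Let $G$ be a group. The \emph{defect} of a map $\varphi \colon G \to \R$ is
\[D(\varphi) = \sup_{g,h \in G} |\varphi(gh) - \varphi(g) - \varphi(h)|.\]
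We write $\qm(G)$ for the space of \emph{homogeneous quasimorphisms}: the maps of finite defect that restrict to homomorphisms on cyclic subgroups. The quotient $\qm(G)/\Hom(G)$ embeds in the bounded cohomology $\HHH^2_b(G;\R)$. By Bavard Duality \cite{bavard}, it is non-zero exactly when some element of $[G,G]$ has positive \emph{stable commutator length} ($\scl$).

The usual constructions of quasimorphisms start from an action that also allows one to play ping-pong. In the other direction, $\scl$ vanishes on the commutator subgroup in many classes of groups without free subgroups: amenable groups \cite{calegari}, groups of piecewise linear or piecewise projective homeomorphisms of an interval \cite{calePL, FFL}, and groups that obey a law \cite{law}. This leads to a version of the von Neumann--Day problem.
\begin{center}
\emph{If $\qm(G) \neq \Hom(G)$, must $G$ contain a non-abelian free subgroup?}
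\end{center}
One can ask the same under the weaker hypothesis that $\HHH^n_b(G;\R) \neq 0$ for some $n \geq 1$. To our knowledge, both questions have remained open. We answer both in the negative.

\begin{thmA}[Monsters]
\label{A:monster}
There is a two-generated torsion-free simple group $\Gamma$ such that:
\begin{itemize}
\item every proper subgroup of $\Gamma$ is cyclic;
\item every non-identity element of $\Gamma$ has positive $\scl$;
\item $\qm(\Gamma)/\Hom(\Gamma)$ is infinite-dimensional.
\end{itemize}
\end{thmA}

Torsion-free Tarski monsters, that is, non-abelian torsion-free groups whose proper subgroups are cyclic, are due to Olshanskii, who also obtained them as quotients of hyperbolic groups \cite{ols93}. The recent examples of Coulon, Fournier-Facio, Ho and Harrison-Trainor \cite{tarski} admit no loxodromic action on a hyperbolic space, so their $\scl$ vanishes. Ours can be made to retain any finite-dimensional part of the $\scl$ seminorm of a hyperbolic group, with arbitrarily small error.

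\begin{thmA}[Approximation]
\label{A:approx}
Let $G$ be a non-cyclic torsion-free hyperbolic group, let $V$ be a finite-dimensional space of real $1$-boundaries on $G$, and let $0 < \varepsilon < 1$. The group in Theorem \ref{A:monster} can be chosen to be a quotient of $G$ such that
\[(1-\varepsilon)\scl_G(c) \leq \scl_\Gamma(c) \leq \scl_G(c) \quad \text{for all } c \in V.\]
\end{thmA}

In particular, $\Gamma$ can be chosen to have property (T).

\medskip

Our starting point is the work of Fournier-Facio on free $\Q$-groups \cite{FF}. (A \emph{$\Q$-group} is a group in which each map $g \mapsto g^k$, $k \geq 1$, is bijective.) His idea is to force an algebraic property one element at a time, by a move that does not change $\scl$, and then to pass to the colimit. The move is the adjunction of a root, which cannot destroy a free subgroup. We supply a second move: a quotient that pushes a given element into a given non-cyclic subgroup, and that changes $\scl$ as little as we like on a given compact set of chains (Theorem \ref{thm:move}). Using both moves gives the following.

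\begin{thmA}[Roots]
\label{A:roots}
Theorems \ref{A:monster} and \ref{A:approx} remain true if the first item is replaced by: $\Gamma$ is a $\Q$-group, and each of its proper subgroups embeds in $\Q$.
\end{thmA}

Finitely generated divisible groups were first constructed by Guba \cite{guba}; see also \cite{MO}. As a by-product, Theorem \ref{A:roots} provides a finitely generated group with non-trivial positive theory and infinite-dimensional second bounded cohomology, which was left open in \cite[Section 5]{FF}.

A periodic group has no non-zero homogeneous quasimorphisms. Nevertheless, our method applies to the Gromov seminorm $\|\cdot\|$ on its homology.

\begin{thmA}[Torsion]
\label{A:torsion}
Let $G$ be a hyperbolic group and let $0 < \varepsilon < 1$. There is an epimorphism $\pi \colon G \to \Gamma$ onto a periodic group such that $\|\pi_*\alpha\| \geq (1-\varepsilon)\|\alpha\|$ for all $\alpha \in \HHH_2(G;\R)$. In particular, there is a finitely generated periodic group $\Gamma$ with $\HHH^2_b(\Gamma;\R) \neq 0$.
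\end{thmA}

We do not know whether a finitely presented group without non-abelian free subgroups can have $\qm \neq \Hom$.

\medskip

Everything rests on one estimate (Proposition \ref{prop:length}), which says that an efficient surface in a small cancellation quotient uses few new $2$-cells. Arguments of this type have a long history. Cut systems for diagrams on surfaces go back to Olshanskii \cite{ols89}. Muranov \cite{muranov} and Heuer \cite{heuer} used such diagrams to bound commutator length and $\scl$ from below in specific infinitely presented groups. Calegari and Fujiwara \cite{calefuji} played fellow-travelling against Euler characteristic, and our notion of compressing arc follows Chen \cite{chen}. What we add is a form of the estimate that can be iterated, together with a choice of relators on which finitely many given quasimorphisms are small (Lemma \ref{lem:relators}).

\begin{out*}
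Section \ref{s:scl} collects background. Section \ref{s:surfaces} proves the estimate on surfaces, and Section \ref{s:quotients} turns it into the quotient move. Theorems \ref{A:monster}, \ref{A:approx} and \ref{A:roots} are proved in Section \ref{s:monsters}, and Theorem \ref{A:torsion} in Section \ref{s:periodic}.
\end{out*}

\begin{notation*}
The identity element is $e$. When a homomorphism $G \to G'$ is understood, $\scl_{G'}(c)$ denotes the $\scl$ of the image of $c$. Images in a quotient $\bar G$ carry a bar. Surfaces are compact and oriented.
\end{notation*}

\section{Generalities on scl}
\label{s:scl}

We follow \cite[Section 2.6]{calegari}. Let $\CC_1(G)$ be the real vector space with basis $G$, and let $\BB_1(G)$ be the kernel of $\CC_1(G) \to \HHH_1(G;\R)$. Write $\cl_G(g_1 + \dots + g_s)$ for the least number of commutators needed to express some product of conjugates of $g_1, \dots, g_s$. Then $\scl_G(\sum g_i)$ is the limit of $\cl_G(\sum g_i^m)/m$, over those $m$ for which this is finite. This extends to a seminorm on $\BB_1(G)$, and we set $\scl_G = \infty$ outside $\BB_1(G)$. Homomorphisms do not increase $\scl$.

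Each $\varphi \in \qm(G)$ is conjugacy invariant, is bounded by $D(\varphi)$ on commutators, and extends linearly to $\CC_1(G)$.

\begin{theorem}[Bavard Duality {\cite[Theorem 2.79]{calegari}}]
\label{thm:bavard}
For all $c \in \CC_1(G)$,
\[\scl_G(c) = \sup \{ \varphi(c) : \varphi \in \qm(G),\ 2D(\varphi) \leq 1\}.\]
\end{theorem}

Outside $\BB_1(G)$ both sides are infinite, because homomorphisms have zero defect. The next two statements come from \cite{FF}; the second is deduced there from a formula of Chen and Heuer.

\begin{lemma}[{\cite[Lemma 2.1]{FF}}]
\label{lem:colimit}
Let $\Gamma$ be the colimit of a sequence $G_0 \to G_1 \to \cdots$, and let $c \in \CC_1(G_i)$. Then $\scl_\Gamma(c) = \inf_{j \geq i} \scl_{G_j}(c)$.
\end{lemma}

\begin{proposition}[{\cite[Proposition 3.2]{FF}}]
\label{prop:root}
Let $z \in G$ have infinite order, let $k \geq 1$, and let $G' = \langle G, t \mid t^k = z \rangle$. Then $\scl_{G'}(c) = \scl_G(c)$ for all $c \in \CC_1(G)$.
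\end{proposition}

We will use the following facts about a torsion-free hyperbolic group $G$. The centraliser of a non-identity element is cyclic and malnormal, and so roots are unique when they exist. If $z$ generates its centraliser, then the group $G'$ of Proposition \ref{prop:root} is again torsion-free hyperbolic \cite{KM}. Every non-identity element has positive $\scl$ \cite{calefuji}. If $G$ is not cyclic, then $\qm(G)$ is infinite-dimensional \cite{epsfuji}.

Our constructions will carry along one object. We call $K \subset \CC_1(G)$ \emph{heavy} if it is a compact subset of a finite-dimensional subspace, and $\scl_G(c) > 1$ for all $c \in K$. A finite union of heavy sets is heavy.

\begin{lemma}
\label{lem:heavy}
If $K$ is heavy, there are $\eta > 0$ and $\varphi_1, \dots, \varphi_d \in \qm(G)$, $d \geq 1$, such that $2D(\varphi_s) \leq 1$ for all $s$, and $\max_s \varphi_s(c) \geq 1 + \eta$ for all $c \in K$.
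\end{lemma}

\begin{proof}
By Theorem \ref{thm:bavard}, the open sets $\{\varphi > 1\}$ with $2D(\varphi) \leq 1$ cover $K$. Take a finite subcover, and minimise the continuous function $\max_s \varphi_s$ on $K$.
\end{proof}

\section{Surfaces in hyperbolic groups}
\label{s:surfaces}

In this section $G$ is a hyperbolic group, possibly with torsion, with a fixed finite generating set. We write $|g|$ for the word length, $\tau(g) = \lim |g^m|/m$, and $Y^{+t}$ for the $t$-neighbourhood of $Y$ in the Cayley graph. We need Olshanskii's lemma on polygons, in the following weak form. The point is that $C_0$ does not depend on the number of sides.

\begin{lemma}[{\cite[Lemma 25]{ols91}}]
\label{lem:polygon}
There is $C_0 \geq 2$, depending only on the hyperbolicity constant, such that the following holds for all $R \geq C_0$. Suppose that some of the sides of a geodesic $M$-gon have total length greater than $C_0RM$. Then one of these sides, and some other side of the polygon, contain subsegments of length at least $R$ at Hausdorff distance at most $C_0$.
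\end{lemma}

Let $E \leq G$, and let $Y \subset G$ be a non-empty, $E$-invariant, $\kappa$-quasiconvex subset. Set
\[\Delta(t) = \sup_{g \in G \setminus E} \diam\left(Y^{+t} \cap gY^{+t}\right),\]
where empty sets contribute $0$. Realise the inclusion $E \leq G$ by a pair of aspherical complexes $X_E \subset X$.

An \emph{$E$-surface} is a connected surface $\Sigma$ with a map $f \colon \Sigma \to X$, whose boundary components are divided into \emph{inner} and \emph{outer} ones, such that the inner ones map into $X_E$. Each inner component determines a conjugacy class in $E$. If this class is trivial, the component can be capped off by a disc in $X_E$. The \emph{outer length} $B(\Sigma)$ is the sum, over the outer components, of the least word length in the corresponding conjugacy class of $G$.

A \emph{compressing arc} is a properly embedded arc in $\Sigma$ that has both ends on inner components, does not cut off a disc, and whose image is homotopic into $X_E$ relative to its ends. After a homotopy of $f$, we can cut along such an arc. This increases $\chi$ by $1$, and yields one $E$-surface, or two $E$-surfaces neither of which is a disc.

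\begin{proposition}
\label{prop:length}
There is a constant $C$, depending only on $G$, its generating set and $\kappa$, with the following property. Let $\Sigma$ be an $E$-surface without compressing arcs, whose inner components represent $g_1, \dots, g_n \in E$, $n \geq 1$. Then
\[\sum_{i=1}^n \tau(g_i) \leq C\,\big(1 + \Delta(C)\big)\big(1 - \chi(\Sigma) + B(\Sigma)\big).\]
\end{proposition}

\begin{proof}
We may assume that $\Sigma$ is not a disc, and that $\Delta(\kappa + C_0)$ is finite. Write $\chi = \chi(\Sigma)$, and let $\pi_1(\Sigma)$ act on $G$ through $f_*$.

We first assign a set $Y_L \subset G$, equivariantly, to each boundary line $L$ of the universal cover $\tilde\Sigma$. An inner line maps into a component of the preimage of $X_E$ in $\tilde X$. This component corresponds to a coset $gE$, and we put $Y_L = gY$. If two inner lines give the same coset, then every path between them has image homotopic into $X_E$. For an outer line, a generator of its stabiliser maps to some $gwg^{-1}$, with $w$ shortest in its conjugacy class. We put $Y_L = g\langle w \rangle$ for one line in each orbit, and extend equivariantly. The generator then moves every point of $Y_L$ by $|w|$.

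A \emph{cut system} is a family of disjoint properly embedded arcs that cuts $\Sigma$ into a disc, and has exactly one endpoint on each outer component. It consists of $1-\chi$ arcs. To find one, join each outer component to an inner one, and choose the remaining arcs with ends on inner components. A \emph{marking} assigns equivariantly, to each endpoint of each lifted arc, a point of $Y_L$, where $L$ is the line containing that endpoint. The \emph{length} of an arc is the distance between the two marks of any of its lifts. Fix a marked cut system of least total length.

Let $\Pi \subset \tilde\Sigma$ be a lift of the disc. Its boundary consists of $2(1-\chi)$ lifted arcs, two for each arc of the system, alternating with segments of boundary lines. These segments lie on distinct lines. Indeed, the translates of $\Pi$ are arranged in a tree, which each line traverses without backtracking.

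Join the marks along $\partial\Pi$ by geodesics. This gives a polygon in the Cayley graph, with arc sides, inner sides and outer sides. The outer sides have total length $B(\Sigma)$, and we subdivide them into sides of length $1$. The polygon now has $M \leq 4(1-\chi) + B(\Sigma)$ sides. Suitable translates of the inner sides coming from the $i$-th inner component form a path from some point to its image under a conjugate of $g_i$. So the inner sides have total length at least $\sum_i \tau(g_i)$. It therefore suffices to show that their total length is at most $C_0RM$, where
\[R = \Delta(\kappa + C_0) + 2(\kappa + C_0) + 1.\]

Suppose not. Lemma \ref{lem:polygon} gives an inner side $p$, coming from a segment $s$ of a line $L$, and another side $p'$ that has a subsegment $p''$ of length at least $R$ inside $Y_L^{+(\kappa + C_0)}$. Since $R > 1$, the side $p'$ is not outer.

Assume that $p'$ is inner, and comes from a segment $s'$ of a line $L'$. Then $p'' \subset Y_{L'}^{+\kappa}$ as well. Since $R > \Delta(\kappa + C_0)$, the lines $L$ and $L'$ give the same coset. A chord of $\Pi$ from $s$ to $s'$ projects to an embedded arc in $\Sigma$, which does not cut off a disc because $L \neq L'$. This is a compressing arc, a contradiction.

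Assume finally that $p'$ comes from a lift $\tilde\alpha$ of an arc $\alpha$, with marks $y_1, y_2$. Choose $y \in Y_L$ within $\kappa + C_0$ of the midpoint of $p''$. For $i = 1,2$ we have
\[d(y, y_i) \leq d(y_1,y_2) - R/2 + \kappa + C_0 < d(y_1,y_2).\]
Let $s_i$ be the segment of $\partial\Pi$ adjacent to $\tilde\alpha$ at the end marked $y_i$, and let $\beta_i$ be a chord of $\Pi$ from $s$ to $s_i$. One of the two chords, say $\beta_1$, separates $\tilde\alpha$ from the other lift of $\alpha$ in $\partial\Pi$. Cutting $\Pi$ along $\beta_1$ and regluing along $\alpha$ thus gives a disc. So we may replace $\alpha$ by the projection of $\beta_1$. No outer component gains an endpoint, and none loses its endpoint, since the complement is a disc. Hence we have a new cut system. Marking $\beta_1$ with $y$ and $y_1$ decreases the total length, a contradiction.
\end{proof}

\section{Small cancellation quotients}
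\label{s:quotients}

In this section $G$ is torsion-free hyperbolic. Let $e \neq r \in G$ and $\bar G = G/\ncl{r}$. We use Section \ref{s:surfaces} with $E = \langle r \rangle$ and an $E$-invariant $\kappa$-quasiconvex set $Y$, and we put
\[\lambda = \frac{C\,(1+\Delta(C))}{\tau(r)}.\]
Consider an $E$-surface without compressing arcs, whose inner components represent $r^{k_1}, \dots, r^{k_n}$, with all $k_i \neq 0$. Proposition \ref{prop:length} gives
\begin{equation}
\label{eq:count}
n \leq \sum_i |k_i| \leq \lambda\,\big(1 - \chi(\Sigma) + B(\Sigma)\big).
\end{equation}

For a chain $c = \sum a_i g_i$, write $|c| = \sum |a_i|\,|g_i|$.

\begin{lemma}
\label{lem:estimate}
Suppose that $\lambda \leq 1/2$. Let $\varphi \in \qm(G)$, and set $\theta = \lambda\,(D(\varphi) + |\varphi(r)|)$. If $c \in \CC_1(G)$ and $\scl_{\bar G}(c) < \infty$, then
\[\varphi(c) \leq \big(2D(\varphi) + 4\theta\big)\scl_{\bar G}(c) + 2\theta\,|c|.\]
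\end{lemma}

\begin{proof}
Let $w \in G$ be such that $\bar w$ is a product of $h$ commutators. Then $w$ is a product of $h$ commutators and some conjugates of $r^{\pm1}$. So there is an $E$-surface of genus at most $h$ with a single outer component, which represents $w$. Choose such a surface $\Sigma$ with $\chi(\Sigma)$ maximal.

No inner component is trivial, since capping it off would increase $\chi$. There is no compressing arc either. Otherwise, cut along it and keep the piece containing the outer component. The genus does not increase. The Euler characteristic increases, because the discarded piece, if any, is not a disc.

Let $k = \sum_i |k_i|$. We have $1 - \chi(\Sigma) \leq 2h + n \leq 2h + k$, so \eqref{eq:count} and $\lambda \leq 1/2$ give
\begin{equation}
\label{eq:cells}
k \leq 2\lambda\,(2h + |w|).
\end{equation}
The surface $\Sigma$ expresses $w$ in $G$ as a product of at most $h$ commutators and $n$ conjugates of the elements $r^{\pm k_i}$. Therefore
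\begin{equation}
\label{eq:word}
|\varphi(w)| \leq (2h + n)D(\varphi) + k\,|\varphi(r)| \leq \big(2D(\varphi) + 4\theta\big)h + 2\theta\,|w|.
\end{equation}

Now let $c = g_1 + \dots + g_s$, and put $w_m = g_1^m \cdots g_s^m$. Changing one conjugator costs at most one commutator, so $\cl_{\bar G}(\bar w_m) \leq \cl_{\bar G}(\sum \bar g_i^m) + s$. Also $|w_m| \leq m|c|$ and $|\varphi(w_m) - m\varphi(c)| \leq sD(\varphi)$. Apply \eqref{eq:word} to $w_m$, divide by $m$, and let $m \to \infty$ along values with $\bar w_m \in [\bar G, \bar G]$. This proves the lemma for $c$.

Rational chains follow by scaling, after replacing each term $-g$ by $g^{-1}$. Finally, the chains with a given finite support whose image lies in $\BB_1(\bar G)$ form a rationally defined subspace, on which both sides of the inequality are continuous.
\end{proof}

\begin{lemma}
\label{lem:centraliser}
Let $e \neq z \in G$, and suppose that $\lambda\,(2 + 2|z|) < 1$. Then $\bar z \neq e$, and the centraliser of $\bar z$ is the image of the centraliser of $z$.
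\end{lemma}

\begin{proof}
If $\bar z = e$, then \eqref{eq:cells} with $w = z$ and $h = 0$ gives $k = 0$. So $\Sigma$ is a disc and $z = e$, a contradiction.

Let $t \in G$ be such that $\bar t$ commutes with $\bar z$. Consider planar $E$-surfaces with exactly two outer components, mapped to the based loops $z$ and $z^{-1}$, such that some path between their basepoints maps to an element of $\langle \bar z \rangle \bar t$ in $\bar G$. Every such path then does so, because the inner components die in $\bar G$. These surfaces exist, since $[z,t] \in \ncl{r}$. Choose one with $\chi$ maximal.

A compressing arc cannot separate the two outer components, since that would give $\bar z = e$. So, as in the previous proof, there are no compressing arcs and no trivial inner components. If there are $n \geq 1$ inner components, \eqref{eq:count} gives
\[n \leq \lambda\,(1 + n + 2|z|) \leq \lambda n\,(2 + 2|z|) < n.\]
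Hence the surface is an annulus. It provides an element of $G$ that commutes with $z$ and maps into $\langle \bar z \rangle \bar t$.
\end{proof}

Lemma \ref{lem:estimate} is useful only if $\lambda\,|\varphi(r)|$ is small, which is more than small cancellation provides. We arrange this by the pigeonhole principle. Below, $\Delta_q$ denotes the function $\Delta$ for the pair $(\langle r_q \rangle, Y_q)$.

\begin{lemma}
\label{lem:relators}
Let $H \leq G$ be non-cyclic, let $x \in G \setminus H$, and let $\varphi_1, \dots, \varphi_d \in \qm(G)$. There are a finite generating set of $G$, elements $r_q \in xH$, and $\langle r_q \rangle$-invariant quasi-geodesic lines $Y_q$ with constants independent of $q$, such that as $q \to \infty$:
\begin{enumerate}
\item $1/\tau(r_q) = O(2^{-q})$;
\item $\Delta_q(t) = O(q)$ for each fixed $t$;
\item $|\varphi_s(r_q)| = O(2^{q - q/d})$ for each $s$.
\end{enumerate}
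\end{lemma}

\begin{proof}
By a theorem of Kapovich \cite[Theorem C]{kapovich}, $H$ contains a free group $P = \langle a, b \rangle$ of rank two that is malnormal and quasiconvex in $G$. In particular, for each $t$, the $t$-neighbourhoods of distinct cosets of $P$ have intersections of uniformly bounded diameter. Fix a generating set containing $a$, $b$ and $x$.

Take a de Bruijn word of order $2q$: a positive word in $a,b$ of length $2^{2q}$, in which no word of length $2q$ occurs twice. Cut it into $2^q$ consecutive pieces $U_i$ of length $2^q$. The vectors $(\varphi_s(U_i))_s$ are $2^q$ points in a cube of side $O(2^q)$ in $\R^d$. So two of them, say for $i \neq j$, are at distance $O(2^{q-q/d})$. Let $W$ be the reduced form of $U_iU_j^{-1}$, and set $r_q = xW$. The third item follows.

We have $W = U'U''^{-1}$, where $U'$ and $U''$ arise from $U_i$ and $U_j$ by deleting a common suffix of length less than $2q$. So $W$ has length at least $2^q$ for large $q$. A subword of length $4q$ of $W$ or $W^{-1}$ begins with a positive word of length $2q$, or ends with a negative one. Consequently:
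\begin{equation}
\label{eq:unique}
\text{no word of length $4q$ has two occurrences in $W$ and $W^{-1}$ taken together.}
\end{equation}

Let $Y_q$ be the path through $e$ labelled $\cdots xWxW \cdots$. It consists of \emph{$W$-segments}, lying in the cosets $r_q^i xP$, joined by edges labelled $x$. The $W$-segments are uniform quasi-geodesics, because $P$ is quasiconvex. Consecutive ones lie in distinct cosets, because $x \notin P$, so the Gromov products at the junctions are uniformly bounded. By the local-to-global principle, the $Y_q$ are uniform quasi-geodesics for large $q$. The first item follows.

For the second item, fix $t$. In this paragraph, constants may depend on $t$, but not on $q$ or $A$. Suppose that $Y_q^{+t} \cap gY_q^{+t}$ has diameter at least $Aq$, where $A$ is a large number and $q$ is large compared to $A$. By the Morse lemma, $Y_q$ and $gY_q$ contain subpaths of length comparable to $Aq$ at bounded Hausdorff distance. Each of them is shorter than $W$, so it contains at most one of the joining edges. Shrinking them by a bounded factor, we may assume that they lie in $W$-segments $\sigma \subset Y_q$ and $\sigma' \subset gY_q$. Since they are long, $\sigma$ and $\sigma'$ lie in the same coset of $P$. This coset is a quasi-isometrically embedded copy of the Cayley tree of $P$, in which $\sigma$ and $\sigma'$ are geodesics. So they share a subsegment of length comparable to $Aq$, which exceeds $4q$ if $A$ is large enough. By \eqref{eq:unique}, $\sigma = \sigma'$ as oriented paths. Comparing initial points gives $r_q^i x = g r_q^{i'} x$ for some $i, i'$, and so $g \in \langle r_q \rangle$. Thus $\Delta_q(t) \leq Aq$.
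\end{proof}

We use small cancellation theory over hyperbolic groups only through the following standard statement.

\begin{theorem}[{\cite[Lemmas 6.7 and 7.2]{ols93}; see also \cite[Section 6]{coulon}}]
\label{thm:sc}
Let $G$ be torsion-free hyperbolic. Let $r_q \in G$ preserve quasi-geodesic lines $Y_q$ with constants independent of $q$. Suppose that $(1 + \Delta_q(t))/\tau(r_q) \to 0$ for each $t$. Then $G/\ncl{r_q}$ is torsion-free hyperbolic for all large $q$.
\end{theorem}

We can now establish the quotient move.

\begin{theorem}
\label{thm:move}
Let $G$ be torsion-free hyperbolic, let $H \leq G$ be non-cyclic, and let $x \in G$. Let $K \subset \CC_1(G)$ be heavy, and let $Z \subset G \setminus \{e\}$ be finite. Then $G$ has a torsion-free hyperbolic quotient $\bar G$ such that:
\begin{enumerate}
\item $\bar x \in \bar H$;
\item the image of $K$ is heavy;
\item for all $z \in Z$ we have $\bar z \neq e$, and the centraliser of $\bar z$ is the image of that of $z$.
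\end{enumerate}
\end{theorem}

\begin{proof}
If $x \in H$, take $\bar G = G$. Otherwise, let $\eta$ and $\varphi_1, \dots, \varphi_d$ be given by Lemma \ref{lem:heavy}, and let $r_q$ be given by Lemma \ref{lem:relators}. Take $\bar G = G/\ncl{r_q}$ with $q$ large. It is torsion-free hyperbolic by Theorem \ref{thm:sc}, and the first item holds because $r_q \in xH$.

The sets $Y_q$ are uniformly quasiconvex, so the constant $C$ does not depend on $q$. Hence $\lambda = O(q2^{-q})$, and Lemma \ref{lem:centraliser} gives the third item. Moreover,
\[\theta_q := \max_s \lambda\,\big(D(\varphi_s) + |\varphi_s(r_q)|\big) = O(q\,2^{-q/d}).\]
If some $c \in K$ had $\scl_{\bar G}(c) \leq 1$, then Lemma \ref{lem:estimate} would give
\[1 + \eta \leq \max_s \varphi_s(c) \leq 1 + 4\theta_q + 2\theta_q \max_{c' \in K} |c'|.\]
This is false for large $q$, which proves the second item.
\end{proof}

\section{Monsters}
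\label{s:monsters}

\begin{proof}[Proof of Theorems \ref{A:monster}, \ref{A:approx} and \ref{A:roots}]
Let $G$, $V$ and $\varepsilon$ be as in Theorem \ref{A:approx}. We build homomorphisms $G = G_0 \to G_1 \to \cdots$ of torsion-free hyperbolic groups, and heavy sets $K_j \subset \CC_1(G_j)$ such that $K_{j+1}$ contains the image of $K_j$. We also keep finite sets $Z_j \subset G_j \setminus \{e\}$, starting from $Z_0 = \emptyset$. These are only needed for Theorem \ref{A:monster}, and stay empty for Theorem \ref{A:roots}.

Choose a complement $V'$ in $V$ to the subspace on which $\scl_G$ vanishes. Choose also a commutator $g_0 \neq e$ in $G$. Let $K_0$ consist of the sphere $\{c \in V' : \scl_G(c) = (1-\varepsilon)^{-1}\}$, together with a real multiple of the chain $g_0$ whose $\scl$ exceeds $1$. Since the $K_j$ are heavy, $g_0$ survives in every $G_j$, and so no $G_j$ is cyclic.

At each step we carry out one of the following tasks. Data that are not mentioned are left unchanged, or replaced by their images.
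\begin{enumerate}
\item[(a)] \emph{Generation, for elements $u,v,x$.} If $u$ and $v$ do not commute in $G_j$, apply Theorem \ref{thm:move} to $H = \langle u,v \rangle$, $x$, $K_j$ and $Z_j$.
\item[(b)] \emph{Positivity, for an element $g$.} If $g \neq e$ in $G_j$, add to $K_j$ a real multiple of the chain $g$ whose $\scl$ exceeds $1$.
\item[(c)] \emph{Dimension, for an integer $n$.} Choose $n$ elements of $\qm(G_j)$, and $n$ elements of $G_j$ on which they are linearly independent. The latter span a subspace $V_n \subset \CC_1(G_j)$. By Theorem \ref{thm:bavard}, a large enough sphere about $0$ in $V_n$ is heavy. Add it to $K_j$.
\item[(d)] \emph{Centralisers, for an element $g$.} If $g \neq e$ in $G_j$, add $g$ to $Z_j$.
\item[(d$'$)] \emph{Roots, for an element $g$ and an integer $k \geq 1$.} If $g \neq e$ in $G_j$, let $z$ generate its centraliser, and put $G_{j+1} = \langle G_j, t \mid t^k = z \rangle$. Then $g$ has a $k$-th root in $G_{j+1}$, and $K_j$ stays heavy by Proposition \ref{prop:root}.
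\end{enumerate}
We use (a)--(d) for Theorem \ref{A:monster}, and (a)--(c) with (d$'$) for Theorem \ref{A:roots}. Each $G_i$ gives rise to countably many tasks. By a diagonal enumeration, we arrange that each of them is carried out, on the images of its elements, at some step $j \geq i$. Let $\Gamma$ be the colimit. It is torsion-free.

By Lemma \ref{lem:colimit}, $\scl_\Gamma \geq 1$ on every $K_j$. For $K_0$, this gives the inequalities of Theorem \ref{A:approx}, and shows that the image of $G$ in $\Gamma$ is non-abelian. By (b), every non-identity element of $\Gamma$ has positive $\scl$. By (c), $\scl_\Gamma$ is positive on $V_n \setminus \{0\}$. So Theorem \ref{thm:bavard} shows that the evaluation map $\qm(\Gamma) \to V_n^*$ is onto, and $\qm(\Gamma)$ is infinite-dimensional.

If $u,v \in \Gamma$ do not commute, then their lifts do not commute at any stage. So (a) shows that $\langle u,v \rangle = \Gamma$. Hence $\Gamma$ is two-generated, $G \to \Gamma$ is onto, and every proper subgroup of $\Gamma$ is abelian. Finitely many commuting elements already commute in some $G_j$, where they generate a cyclic group. Thus every proper subgroup is locally cyclic, and embeds in $\Q$.

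Suppose that $g \neq e$ lies in a proper normal subgroup, and let $u,v$ generate $\Gamma$. Then $g$ commutes with $ugu^{-1}$ and $vgv^{-1}$, and this holds already for lifts in some $G_j$. Centralisers in $G_j$ are cyclic and malnormal, so $u$ and $v$ commute, which is absurd. Therefore $\Gamma$ is simple. In particular $\Hom(\Gamma) = 0$.

Suppose that we used (d), and let $e \neq g \in \Gamma$. A lift of $g$ enters some $Z_i$. From then on, its centraliser in each $G_j$ is the image of its cyclic centraliser in $G_i$. So the centraliser of $g$ in $\Gamma$ is cyclic. Proper subgroups are abelian, and hence they are cyclic.

Suppose instead that we used (d$'$). Then every element of $\Gamma$ has roots of all orders. They are unique, because an equation $u^k = v^k$ holds already in some $G_j$. So $\Gamma$ is a $\Q$-group.
\end{proof}

\section{Periodic groups}
\label{s:periodic}

The Gromov seminorm on the real homology of a space, or of a pair, is induced by the $\ell^1$-norm on singular chains. We use four standard facts.
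\begin{enumerate}
\item[(i)] A map of connected complexes that is an isomorphism on fundamental groups preserves the seminorm \cite{gromov}.
\item[(ii)] For an integral class $\alpha$ of degree two, $\|\alpha\|$ is the infimum of $\frac{2}{\ell}\sum_j \max\{-\chi(S_j), 0\}$, over maps from closed surfaces with components $S_j$ that represent $\ell\alpha$ with $\ell \geq 1$ \cite[Section 2.3]{heuerloeh}.
\item[(iii)] The fundamental class of a connected surface $(\Sigma, \partial\Sigma)$ has seminorm $2\max\{-\chi(\Sigma), 0\}$ \cite{gromov}.
\item[(iv)] If $E$ is amenable, then $\HHH_2(X;\R) \to \HHH_2(X, X_E;\R)$ preserves the seminorm. This is dual to the isometric isomorphism $\HHH^2_b(X,X_E) \to \HHH^2_b(X)$ of \cite{BBFIPP}.
\end{enumerate}

\begin{proposition}
\label{prop:filling}
Let $G$ be hyperbolic, let $g \in G$ have infinite order, and let $0 < \varepsilon < 1$. There is $m \geq 1$ such that $\bar G = G/\ncl{g^m}$ is hyperbolic, and $\|\bar\alpha\| \geq (1-\varepsilon)\|\alpha\|$ for all $\alpha \in \HHH_2(G;\R)$.
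\end{proposition}

\begin{proof}
Let $E$ be the maximal virtually cyclic subgroup containing $g$. It is quasiconvex and almost malnormal. So Section \ref{s:surfaces} applies with $Y = E$, and $C' = C(1+\Delta(C))$ is finite. By the Dehn filling theorem \cite{osin}, there are arbitrarily large $m$ such that $N = \langle g^m \rangle$ is normal in $E$, the map $E/N \to \bar G$ is injective, and $\bar G$ is hyperbolic. Fix such an $m$ with $2C' \leq \varepsilon m\,\tau(g)$.

Let $\Sigma$ be an $E$-surface without outer components. It defines a class $[\Sigma] \in \HHH_2(X,X_E;\R)$. This class is unchanged by capping off trivial components, and is additive under cutting along compressing arcs. Let $n(\Sigma)$ be the number of boundary components that represent elements of $N$, and let $k(\Sigma) = -\chi(\Sigma) - n(\Sigma)$. We claim that
\begin{equation}
\label{eq:claim}
(1-\varepsilon)\,\|[\Sigma]\| \leq 2\max\{k(\Sigma), 0\}.
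\end{equation}

We argue by induction on $-\chi(\Sigma)$. If $\chi(\Sigma) \geq 0$ or $\Sigma$ is closed, the claim follows from (iii), so assume otherwise. If some boundary component is trivial, cap it off. This lowers $-\chi$ and preserves $k$. So assume that there is no such component.

If there is no compressing arc, Proposition \ref{prop:length} gives
\[n(\Sigma)\,m\,\tau(g) \leq C'(1-\chi(\Sigma)) \leq -2C'\chi(\Sigma).\]
Thus $k(\Sigma) \geq -(1-\varepsilon)\chi(\Sigma)$, and the claim follows from (iii).

Otherwise, cut along a compressing arc. This lowers $-\chi$ by $1$. It lowers $n$ by at most $1$, because merging two components in $N$ produces a component in $N$. So the total value of $k$ does not increase. If the result is connected, we conclude by induction. If it consists of $\Sigma_1$ and $\Sigma_2$, then neither is a disc, so the induction hypothesis applies to both. This settles the case where $k(\Sigma_1), k(\Sigma_2) \geq 0$.

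Suppose then that $k(\Sigma_1) < 0$. This means that $\Sigma_1$ is planar, with at most one boundary component outside $N$. Such a component would be trivial in $\bar G$, which contradicts the injectivity of $E/N \to \bar G$. So all components of $\partial\Sigma_1$ lie in $N$, and $k(\Sigma_1) = -2$. The component of $\partial\Sigma$ that was cut therefore lies in $N$ if and only if the new component of $\partial\Sigma_2$ does. Hence $n(\Sigma) = n(\Sigma_1) + n(\Sigma_2) - 1$, which gives $k(\Sigma) = k(\Sigma_1) + k(\Sigma_2) + 2 = k(\Sigma_2)$. By induction $\|[\Sigma_1]\| = 0$, and \eqref{eq:claim} for $\Sigma$ follows from \eqref{eq:claim} for $\Sigma_2$.

Now attach a disc $D$ to $X_E$ along $g^m$, and put $\bar X = X \cup D$. By (i), $\|\bar\alpha\|$ is the seminorm of $\alpha$ in $\bar X$. Suppose that $\alpha$ is integral, and let $\bigsqcup S_j \to \bar X$ be a closed surface representing $\ell\alpha$. By transversality, we may assume that each $S_j$ is the union of an $E$-surface $\Sigma_j$ and some discs mapped homeomorphically onto the cell $D$. Then $k(\Sigma_j) = -\chi(S_j)$. By excision, $\sum_j [\Sigma_j]$ is the image of $\ell\alpha$ in
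\[\HHH_2(X,X_E;\R) \cong \HHH_2(\bar X, X_E \cup D;\R).\]
So (iv) and \eqref{eq:claim} give
\[(1-\varepsilon)\,\ell\,\|\alpha\| \leq 2\sum_j \max\{-\chi(S_j), 0\},\]
and (ii) gives $(1-\varepsilon)\|\alpha\| \leq \|\bar\alpha\|$. Since $\HHH_2(G;\R)$ is finite-dimensional, this extends to all classes by homogeneity and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A:torsion}]
Enumerate $G = \{g_0, g_1, \dots\}$, and choose $\varepsilon_j > 0$ with $\prod_j (1-\varepsilon_j) \geq 1-\varepsilon$. Set $G_0 = G$. If $g_j$ has finite order in $G_j$, set $G_{j+1} = G_j$. Otherwise, obtain $G_{j+1}$ by applying Proposition \ref{prop:filling} to $g_j$ and $\varepsilon_j$. The colimit $\Gamma$ is periodic.

A cycle in the bar complex of $\Gamma$ representing $\pi_*\alpha$ involves finitely many elements, and so does a chain witnessing this. Hence it lifts to a cycle of the same norm that represents the image of $\alpha$ in some $G_j$. Therefore $\|\pi_*\alpha\| \geq (1-\varepsilon)\|\alpha\|$.

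Finally, let $G$ be the fundamental group of the closed orientable surface of genus two. Its fundamental class has seminorm $4$, so its image in $\Gamma$ has positive seminorm. By the duality between the seminorm and bounded cohomology \cite{gromov}, $\HHH^2_b(\Gamma;\R) \neq 0$.
\end{proof}

\end{document}
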